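\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{question}{Question}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Spectral domains in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Fuglede's conjecture for bounded planar domains with locally connected
closure. In particular, a simple polygon or a Jordan domain has an orthogonal
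basis of exponentials if and only if it tiles the plane by a lattice.
\end{abstract}

\maketitle

\section{Introduction}

Fourier series are available on an interval, a square and a regular hexagon,
and each of these shapes also fills space by translation. It is an old problem
to decide when the two properties come together. A measurable set
$\Omega\subset\R^d$ with $0<|\Omega|<\infty$ is \emph{spectral} if there is a set
$\Lambda\subset\R^d$ such that the functions
$e_\lambda(x)=e^{2\pi i\ip{\lambda}{x}}$, $\lambda\in\Lambda$, form an orthogonal
basis of $L^2(\Omega)$. It \emph{tiles} if a countable family of its translates
covers almost every point of $\R^d$ exactly once.

Fuglede \cite{F74} met these notions while studying commuting self-adjoint
extensions of the partial derivatives on a \emph{domain}, that is, a nonempty
connected open set. He showed that a set which tiles by a lattice is spectral,
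and he conjectured that spectral sets and tiles are the same. Tao \cite{T04}
disproved this for $d\ge5$, and both implications fail already for $d=3$
\cite{KM06,FMM06}. Greenfeld and Kolountzakis \cite{GK} obtained connected
counterexamples, at the price of additional dimensions.

The conjecture is true for convex bodies. This is due to Iosevich, Katz and Tao
\cite{IKT03} in the plane, and to Lev and Matolcsi \cite{LM22} in every
dimension. For nonconvex sets there are several necessary conditions. A spectral
polytope has the same total facet area in any two opposite directions
\cite{KP02}, and it is equidecomposable to a cube by translations \cite{LL21}.
A bounded spectral set tiles its complement weakly, which means that
$\one_\Omega*\mu=\one_{\R^d\setminus\Omega}$ almost everywhere for a positive
measure $\mu$ \cite{LM22}. Consequences of this for nonconvex sets are developed
in \cite{KLM23}.

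In the plane, connected tiles are much better understood than connected spectral
sets. A simply connected polyomino which tiles also tiles by a lattice
\cite{WL84}. Beauquier and Nivat \cite{BN91} characterized such polyominoes by a
division of the boundary into six arcs, opposite arcs being translates of each
other. Kenyon \cite{Ke92} proved that a topological disk which tiles admits a
lattice tiling. All these tiles are therefore spectral. To our knowledge, the
converse has remained open even for polyominoes. We single out two forms of the
problem.

\begin{question}\label{q:main}
Let $\Omega\subset\R^2$ be spectral.
\begin{enumerate}
\item[(i)] If $\Omega$ is a simple polygon, must it tile the plane?
\item[(ii)] If $\Omega$ is the interior of a Jordan curve, must it tile the plane?
\end{enumerate}
\end{question}

We show that the answer to both parts is yes. This is a special case of the
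following theorem.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^2$ be a bounded domain whose closure is locally connected.
Then the following are equivalent.
\begin{enumerate}
\item[(i)] $\Omega$ is spectral.
\item[(ii)] $\Omega$ tiles the plane by translations.
\item[(iii)] $\Omega$ tiles the plane by a lattice.
\item[(iv)] $\Omega\times K$ is spectral for some $k\ge1$ and some measurable
$K\subset\R^k$ with $0<|K|<\infty$.
\end{enumerate}
\end{theorem}

The hypothesis holds for every Jordan domain, whether or not its boundary is
rectifiable. It also holds for every bounded Lipschitz domain, and for the
interior of a finite union of polygons when this interior is connected. Simple
connectivity is not assumed. The new implications are those from (i) and (iv) to
(iii). The implication from (ii) to (iii), which is essentially Kenyon's
theorem, comes out of the same argument. For convex $\Omega$, the statement about
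products is contained in \cite{GL20,KLM23}.

\begin{remark}
The proof uses local connectedness to obtain a boundary curve. We do not settle
the conjecture for planar domains whose closure is not locally connected, or for
unbounded domains.
\end{remark}

Our first step resembles the window argument with which Wan \cite{W26} ruled out
Riesz bases of exponentials on disks and triangles. That argument refines the
translation method of Kozma, Nitzan and Olevskii \cite{KNO23}. A different proof
of the same result was found independently by Ortega-Cerd\`a \cite{OC26}.
Call a translate of $\Omega$ a \emph{window}. Wan takes one function $f$ supported
in a small ball and expands it on a family of windows which contain that ball.
Each expansion continues $f$ to the whole space and is zero on the rest of its
own window. Hence its energy on any other window is confined to the difference
of the two, and geometry decides whether there is room for it.

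For an orthogonal basis, all these continuations are one function $F$, so we do
not need the compactness step of \cite{W26}. The function $F$ lives near a fixed
closed set $\Sigma$, and $\Omega+t$ is disjoint from $\Omega$ for every nonzero
$t\in\Sigma$. Up to this point the argument gives known facts: the support
condition of Kolountzakis \cite{Ko00} and a form of weak tiling. We add a second
function $g$, supported near a point $t\in\Sigma$, with continuation $G$. The
integral of $F\overline G$ is the same over every window, and $f,g$ can be chosen
so that it is not zero. Thus $F$ and $G$ must overlap in every window. In
geometric terms,
\begin{quote}
for $t\in\Sigma$, each point outside $\overline\Omega\cup(\overline\Omega+t)$ lies
in the closure of a third translate $\Omega+s$ which is disjoint from both
$\Omega$ and $\Omega+t$, and which again has $s,s-t\in\Sigma$.
\end{quote}
Weak tiling only provides translates which avoid one given copy of $\Omega$.
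Here they avoid two.

Let us explain how this produces a tiling when $S=\overline\Omega$ is a simple
polygon. Suppose that $S+t$ touches $S$, where $t\in\Sigma\setminus\{0\}$. The two
copies cannot enclose a hole, because no third copy would fit into it. So they
meet in an arc $C_0$, and a third copy $S+s$ reaches the last point $b$ of this
arc. The translates by $t,s,s-t,-t,-s,t-s$ then touch $S$ along six arcs
$C_0,\dots,C_5$. These occur in cyclic order and leave at most three gaps
$G_1,G_3,G_5$, as in Figure~\ref{fig:arcs}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.75,every node/.style={font=\footnotesize}]
\foreach \x/\y in {1.732/0,0.866/1.5,-0.866/1.5,-1.732/0,-0.866/-1.5,0.866/-1.5}{
  \draw[shift={(\x,\y)},fill=black!8,draw=black!55]
  (0.866,-0.15)--(0.866,0.5)--(0.303,0.825)--(-0.303,0.825)--(-0.866,0.5)
  --(-0.866,-0.15)--(-0.563,-0.675)--(0,-1)--(0.563,-0.675)--cycle;}
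\draw[fill=blue!10,line width=0.9pt]
  (0.866,-0.15)--(0.866,0.5)--(0.303,0.825)--(-0.303,0.825)--(-0.866,0.5)
  --(-0.866,-0.15)--(-0.563,-0.675)--(0,-1)--(0.563,-0.675)--cycle;
\draw[red!75!black,line width=1.8pt] (0.303,0.825)--(-0.303,0.825)
  (-0.866,-0.15)--(-0.563,-0.675) (0.563,-0.675)--(0.866,-0.15);
\fill (0.866,0.5) circle (0.03);
\node at (1.0,0.42) {$b$};
\node at (0,0) {$S$};
\node at (1.732,0) {$S+t$};
\node at (0.866,1.5) {$S+s$};
\node at (-0.866,1.5) {$S+s-t$};
\node at (-1.732,0) {$S-t$};
\node at (-0.866,-1.5) {$S-s$};
\node at (0.866,-1.5) {$S+t-s$};
\node at (0.70,0.16) {$C_0$};
\node at (0.49,0.52) {$C_1$};
\node at (0,0.66) {$G_1$};
\node at (-0.49,0.52) {$C_2$};
\node at (-0.70,0.16) {$C_3$};
\node at (-0.55,-0.32) {$G_3$};
\node at (-0.20,-0.69) {$C_4$};
\node at (0.20,-0.69) {$C_5$};
\node at (0.55,-0.32) {$G_5$};
\end{tikzpicture}
\caption{Three translates $S$, $S+t$, $S+s$ with a common point $b$ determine six
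contact arcs and three gaps on $\partial S$. We choose $t$ so that the gaps close.}
\label{fig:arcs}
\end{figure}

Let $\ell(t)$ be the length of the boundary from the first point of
$S\cap(S+t)$ to the first point of $S\cap(S-t)$. Since $C_3$ is a translate of
$C_0$, the figure shows that
\begin{equation*}
\ell(s)-\ell(t)=\operatorname{length}(G_3).
\end{equation*}
If $t$ maximizes $\ell$, then $G_3$ must be a point. The other two gaps close with
it, and we obtain the six arcs of Beauquier and Nivat. In the actual proof we
replace length by a count of steps of size $\eps$. This makes the maximum exist
and applies to every Jordan curve.

In Section~\ref{sec:main} we carry out our window argument, which is valid in all
dimensions, and reduce the equivalence of (i)--(iii) to a geometric statement.
That statement is proved in Section~\ref{sec:geometry}. In
Section~\ref{sec:weaker} we treat products, which completes the proof of
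Theorem~\ref{thm:main}, and bases which are only nearly orthogonal.

\section{Main proof}\label{sec:main}

In this section $\Omega\subset\R^d$ is any nonempty bounded open set, and
$S=\overline\Omega$. Note that $v\notin\Omega-\Omega$ exactly when $\Omega$ and
$\Omega+v$ are disjoint. In that case each of these open sets also misses the
closure of the other. Our criterion is the following.

\begin{theorem}\label{thm:criterion}
Suppose that $\Omega$ is spectral, or that $\Omega$ tiles. Then
$|\partial\Omega|=0$, and there is a closed set $\Sigma\subset\R^d$ with the
following properties.
\begin{enumerate}
\item[(a)] $\Sigma=-\Sigma$ and $\Sigma\cap(\Omega-\Omega)=\{0\}$.
\item[(b)] For every $t\in\Sigma$ and $x\in\R^d$ there is $s$ such that
\begin{equation*}
s\in\Sigma,\qquad s-t\in\Sigma,\qquad x\in S+s.
\end{equation*}
\end{enumerate}
\end{theorem}

For spectral sets, the assertion $|\partial\Omega|=0$ is due to Lev and Matolcsi
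\cite{LM22}, and the case $t=0$ of (b) follows from their weak tiling theorem. We
prove everything from the beginning, since the same proof will be used for
products.

Assume first that $\Omega$ is spectral. After a dilation, $|\Omega|=1$ and
$\{e_\lambda\}_{\lambda\in\Lambda}$ is an orthonormal basis of $L^2(\Omega)$.
Translation multiplies each $e_\lambda$ by a number of modulus one, so the same
system is an orthonormal basis on every window. If a bounded set $U$ is covered by
$m$ windows, then
\begin{equation}\label{eq:bessel}
\int_U\Bigl|\sum_\lambda c_\lambda e_\lambda\Bigr|^2
\le m\sum_\lambda|c_\lambda|^2.
\end{equation}
Let $f\in L^2(\R^d)$ have compact support, and put
$\widehat f(\lambda)=\int f\,\overline{e_\lambda}$. By \eqref{eq:bessel} and duality,
these numbers are square summable. Therefore the series
\begin{equation*}
F=\sum_{\lambda\in\Lambda}\widehat f(\lambda)e_\lambda
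\end{equation*}
converges in $L^2$ on bounded sets. We call $F$ the \emph{continuation} of $f$.
For every window $V$,
\begin{equation}\label{eq:reproduce}
\supp f\subset V\quad\Longrightarrow\quad F=f\ \text{ almost everywhere on }V.
\end{equation}
If $g$ is a second such function, with continuation $G$, then Parseval's identity
gives
\begin{equation}\label{eq:window}
[f,g]:=\sum_{\lambda\in\Lambda}\widehat f(\lambda)\overline{\widehat g(\lambda)}
=\int_{\R^d}F\,\overline g=\int_WF\,\overline G
\qquad\text{for every window }W.
\end{equation}
The form $[f,g]$ is Hermitian. It does not change when $f$ and $g$ are translated
by the same vector.

We define $\Sigma$ to be the set of all $t\in\R^d$ with the following property:
for every $\eps>0$ there are $f,g$ such that
\begin{equation}\label{eq:sigma}
\supp f\subset B(0,\eps),\qquad\supp g\subset B(t,\eps),\qquad[f,g]\ne0.
\end{equation}
Here $B(t,\eps)$ is the open ball. The next lemma says where the energy of a
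continuation can go.

\begin{lemma}\label{lem:support}
The set $\Sigma$ is closed and satisfies \textup{(a)}. Moreover,
$\supp F\subset\supp f+\Sigma$ for every compactly supported $f\in L^2(\R^d)$.
\end{lemma}

\begin{proof}
Say that $\eps$ \emph{excludes} $t$ if no pair $f,g$ satisfies \eqref{eq:sigma}.
If $\eps$ excludes $t$, then $\eps/2$ excludes every point of $B(t,\eps/2)$.
Thus $\Sigma$ is closed, and all points of a compact set disjoint from $\Sigma$ are
excluded by a single $\eps$. Interchanging $f$ and $g$ and translating by $-t$
shows that $\Sigma=-\Sigma$.

Let $t=y-x$ with $x,y\in\Omega$. For small $\eps$, the window $\Omega-x$ contains
both balls in \eqref{eq:sigma}. Then $[f,g]=\int f\,\overline g$ by
\eqref{eq:reproduce} and \eqref{eq:window}. If $t\ne0$ and $\eps<|t|/2$, this is
zero. If $t=0$, it is positive for $f=g\ne0$. This proves (a).

Now let $g$ have compact support disjoint from the closed set $\supp f+\Sigma$.
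The compact set $\supp g-\supp f$ misses $\Sigma$, so one $\eps$ excludes all its
points. Using a fine grid, write $f$ and $g$ as finite sums of pieces supported in
balls $B(x,\eps)$ and $B(y,\eps)$, with $x\in\supp f$ and $y\in\supp g$.
Translation by $-x$ shows that the form vanishes on each pair of pieces. Hence
$\int F\,\overline g=[f,g]=0$ for every such $g$, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We continue with the spectral case. Fix $t\in\Sigma$ and $x\in\R^d$, and consider
the window $W=\Omega+t-x$. For $\eps>0$, take $f,g$ as in \eqref{eq:sigma}. By
\eqref{eq:window}, the supports of $F$ and $G$ have a common point $u_\eps\in W$.
Lemma~\ref{lem:support} gives
\begin{equation*}
\dist(u_\eps,\Sigma)\le\eps,\qquad\dist(u_\eps-t,\Sigma)\le\eps.
\end{equation*}
Let $u$ be a limit point as $\eps\to0$. Then $u$ and $u-t$ lie in $\Sigma$, and
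$u\in S+t-x$. By symmetry of $\Sigma$, the vector $s=t-u$ satisfies (b).

To see that the boundary is null, put $h(u)=|\partial\Omega\cap(\Omega-u)|$. This
function is uniformly continuous and vanishes outside $S-S$. It vanishes at $0$
because $\Omega$ is open, and on the rest of $\Sigma$ by (a). Let $f$ have norm one
and support in $B(0,\eps)$, where this ball is small enough to lie in a window.
Then $[f,f]=1$, so $F$ has energy one on each window $\Omega-x$. We integrate over
$x\in\partial\Omega$. If $m$ windows cover $S-S$, then Fubini's theorem,
\eqref{eq:bessel} and Lemma~\ref{lem:support} give
\begin{equation*}
|\partial\Omega|=\int|F(u)|^2h(u)\dd u
\le m\sup\{h(u):\dist(u,\Sigma)\le\eps\}.
\end{equation*}
The right-hand side tends to zero with $\eps$.

Finally, suppose that the sets $\Omega+\tau$, $\tau\in\mathcal T$, form a tiling.
They are open, so they are pairwise disjoint and locally finite. None of them
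meets the boundary of any of them, and therefore $|\partial\Omega|=0$. The union of
their closures is closed and has full measure, so it is $\R^d$. Let $\Sigma$ be the
closure of $\mathcal T-\mathcal T$. It satisfies (a) because $\Omega-\Omega$ is
open. If $t=\tau'-\tau$, choose $\tau''\in\mathcal T$ with $x+\tau\in S+\tau''$.
Then $s=\tau''-\tau$ satisfies (b). Since $s$ stays in the compact set $x-S$,
property (b) passes to all $t\in\Sigma$.
\end{proof}

From now on, spectrality enters only through the set $\Sigma$. In
Section~\ref{sec:geometry} we prove the following statement.

\begin{theorem}\label{thm:geometry}
Let $\Omega\subset\R^2$ be a bounded domain with locally connected closure and
$|\partial\Omega|=0$. If a closed set $\Sigma$ satisfies \textup{(a)} and
\textup{(b)}, then $\Omega$ tiles the plane by a lattice.
\end{theorem}

Together, these two theorems show that each of (i) and (ii) in
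Theorem~\ref{thm:main} implies (iii). Conversely, (iii) implies (ii). It also
implies (i), because the characters of the quotient torus form an orthogonal basis
on every fundamental domain of a lattice.

\section{Geometric constructions}\label{sec:geometry}

Throughout this section, $\Omega$ and $\Sigma$ are as in
Theorem~\ref{thm:geometry}. We write $S=\overline\Omega$ and
$v\wedge w=\det(v,w)$. By (a), the set $\Sigma^*=\Sigma\setminus\{0\}$ is closed.
Taking limits in (b), we get the form of that condition which we shall use:
\begin{equation}\label{eq:third}
\begin{gathered}
\text{if $t\in\Sigma$ and $x$ lies in the closure of }
\R^2\setminus\bigl(S\cup(S+t)\bigr),\\
\text{then $x\in S+s$ for some $s$ with $s\in\Sigma^*$ and $s-t\in\Sigma^*$.}
\end{gathered}
\end{equation}

Besides the Jordan--Schoenflies theorem, we use three classical facts.
\begin{enumerate}
\item[(T1)] If a simply connected domain in the sphere has a locally connected
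complement with interior points, then a conformal map of the unit disk onto it
extends continuously to the closed disk (Carath\'eodory; see
\cite[Theorem~2.1]{P92}).
\item[(T2)] If the intersection of two compact connected planar sets is
disconnected, then their union separates the plane (Janiszewski; see
\cite[\S61]{Ku68}).
\item[(T3)] Three disjoint simple arcs which cross a closed annulus from one
boundary curve to the other have the same cyclic order at both ends.
\end{enumerate}

\subsection{Reduction to a Jordan domain}

\begin{lemma}\label{lem:jordan}
The set $S$ is the closure of the interior of a Jordan curve.
\end{lemma}

\begin{proof}
Suppose that $\R^2\setminus S$ has a bounded component $H$. By \eqref{eq:third}
with $t=0$, some translate $\Omega+s$ with $s\in\Sigma^*$ meets $H$. It is connected
and misses $S$, so $\Omega+s\subset H\subset\conv S$. This is impossible for
$s\ne0$.

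Thus the complement $E$ of $S$ in the sphere is connected. It is simply connected
because $S$ is connected. By (T1), a conformal map $\varphi$ of the unit disk onto
$E$ is continuous up to the unit circle. It remains to show that $\varphi$ is
injective on this circle.

Suppose that $\varphi(\zeta_1)=\varphi(\zeta_2)=p$ for two different boundary
points. The images of the radii to $\zeta_1$ and $\zeta_2$ form a Jordan curve $J$
with $J\cap S=\{p\}$. Both sides of $J$ meet $E$, so the two sectors between the
radii are mapped to different sides. The connected set $\Omega$ misses $J$ and lies
on one side. Consider the sector which is mapped to the other side. The image of
its circular arc lies in $S$ and in the closure of that side, so it is $\{p\}$.
By the reflection principle $\varphi$ is constant, a contradiction.
\end{proof}

We now replace $\Omega$ by the interior of $S$. This adds a null set. It does not
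change $\Omega-\Omega$, since the old set is open and dense in the new one. So we
may assume that $\Omega$ is a Jordan domain.

Orient $\partial S$ counterclockwise. For $p,p'\in\partial S$, let $[p,p']$ be the
closed arc from $p$ to $p'$, with $[p,p]=\{p\}$. We count a point as an arc, and
we denote concatenation of arcs by juxtaposition. By the Schoenflies theorem, any
two points of $\partial S$ are joined by a \emph{crosscut}, a simple arc which lies
in $\Omega$ apart from its ends.

\subsection{Two translates}

We first show that the middle one of three collinear translates keeps the other
two apart.

\begin{lemma}\label{lem:collinear}
If $v,w\in\Sigma^*$ point in opposite directions, then
$(S+v)\cap(S+w)=\emptyset$.
\end{lemma}

\begin{proof}
Rotate so that $v$ points to the right, and suppose that $p$ is a common point.
Choose a highest point $q_+$ and a lowest point $q_-$ of $S$, both different from
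$p$. This is possible because $p-v$ is a point of $S$ at the same height as $p$.
Join $q_-$ to $q_+$ by a crosscut, and attach the downward ray at $q_-$ and the
upward ray at $q_+$. The resulting curve $J$ divides the plane into two parts. One
contains all points further right than the whole of $S$, and the other contains
all points further left.

The sets $\Omega+v$ and $\Omega+w$ miss $S$ and lie strictly between the heights of
$q_-$ and $q_+$. Hence they miss $J$. The first reaches further right than $S$ and
the second further left, so they lie on different sides of $J$. It follows that
$p\in J$. But $p\notin\Omega$, and $p$ is neither above $q_+$ nor below $q_-$. Thus
$p$ is one of these two points, a contradiction.
\end{proof}

Define the contact sets and the set of touching vectors by
\begin{equation*}
C(t)=S\cap(S+t),\qquad T=\{t\in\Sigma^*:C(t)\ne\emptyset\}.
\end{equation*}
The set $T$ is compact and symmetric. It is nonempty, by \eqref{eq:third} with
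$t=0$ and $x\in\partial S$. For $t\in T$ we have $C(t)\subset\partial S$ and
$C(-t)=C(t)-t$. Lemma~\ref{lem:collinear} shows that $C(t)$ and $C(-t)$ are
disjoint.

\begin{lemma}\label{lem:arc}
For every $t\in T$, the set $C(t)$ is an arc of $\partial S$.
\end{lemma}

\begin{proof}
Suppose that $C(t)$ is disconnected. By (T2), the complement of $S\cup(S+t)$ has a
bounded component $H$. By \eqref{eq:third}, there is $s$ with $s,s-t\in\Sigma^*$
such that $\Omega+s$ meets $H$. This translate is connected and misses
$S\cup(S+t)$. Therefore
\begin{equation*}
\Omega+s\subset H\subset\conv\bigl(S\cup(S+t)\bigr).
\end{equation*}
Comparing support functions gives $\ip ns\le\max\{0,\ip nt\}$ for all $n\in\R^2$.
So $s$ lies on the segment from $0$ to $t$, and it is not an endpoint.
Lemma~\ref{lem:collinear}, with $v=t-s$ and $w=-s$, now gives $C(t)=\emptyset$.
This contradiction shows that $C(t)$ is connected. It is not all of $\partial S$,
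since it omits the points where $\ip tx$ is minimal on $S$.
\end{proof}

We write $C(t)=[a(t),b(t)]$ for $t\in T$.

\subsection{Three translates}

We next determine the order of the contact arcs. Call a point $q$ of a compact set
$Y$ \emph{extreme in direction} $n\ne0$ if it maximizes $\ip nx$ on $Y$. Each point
of the \emph{outer ray} $\{q+rn:r\ge0\}$ then has $q$ as its unique nearest point
in $Y$. Hence an outer ray meets $Y$ only at its initial point, and outer rays from
different points are disjoint.

We apply (T3) to the annulus between $\partial S$ and a large circle. It shows that
three disjoint simple paths which leave $S$ and end in rays with different
directions start on $\partial S$ in the cyclic order of these directions. In
particular,
\begin{equation}\label{eq:extreme}
\begin{gathered}
\text{three distinct points of $S$, extreme in three different directions,}\\
\text{occur on $\partial S$ in the cyclic order of the directions.}
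\end{gathered}
\end{equation}

\begin{lemma}\label{lem:order}
Let $v,w\in T$ satisfy $w-v\in\Sigma^*$ and $v\wedge w>0$. Let $q\in S$ be extreme
in a direction $n$ with $\ip nv<0$ and $\ip nw<0$. Then $q\notin C(v)\cup C(w)$.
In the linear order on $\partial S\setminus\{q\}$ given by the orientation,
\begin{equation*}
a(v)\le b(v)\le a(w)\le b(w).
\end{equation*}
In particular, a common point of $C(v)$ and $C(w)$ must equal both $b(v)$ and
$a(w)$.
\end{lemma}

\begin{proof}
The first assertion holds because $\ip nx<\ip nq$ on $S+v$ and on $S+w$. Choose
$n_v$ and $n_w$ such that
\begin{equation*}
\ip{n_v}{v}>\max\{0,\ip{n_v}{w}\},\qquad
\ip{n_w}{w}>\max\{0,\ip{n_w}{v}\}.
\end{equation*}
The vectors $n,n_v,n_w$ lie in the open normal cones at the vertices $0,v,w$ of a
positively oriented triangle. So they are in counterclockwise order. Let $q_v$ and
$q_w$ be extreme points of $Y=S\cup(S+v)\cup(S+w)$ in the directions $n_v$ and
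$n_w$. Of the three translates, only $S+v$ contains $q_v$, and only $S+w$ contains
$q_w$. The point $q$ is extreme for $Y$ in direction $n$.

Take different points $p\in C(v)$ and $p'\in C(w)$, and form three paths. The first
is the outer ray from $q$. The second is a crosscut of $\Omega+v$ from $p$ to $q_v$,
followed by the outer ray from $q_v$. The third is a crosscut of $\Omega+w$ from
$p'$ to $q_w$, followed by the outer ray from $q_w$. Since $\Omega$, $\Omega+v$ and
$\Omega+w$ are pairwise disjoint, the paths are disjoint and meet $S$ only at their
initial points. Hence $q,p,p'$ are in counterclockwise order. Thus $p\le p'$ for all
$p\in C(v)$ and $p'\in C(w)$.
\end{proof}

Call a pair $(t,s)$ a \emph{corner} if
\begin{equation*}
t,\ s,\ s-t\in\Sigma^*\qquad\text{and}\qquad S\cap(S+t)\cap(S+s)\ne\emptyset.
\end{equation*}
All three vectors then belong to $T$. Also $t\wedge s\ne0$. Otherwise $0,t,s$ would
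be distinct collinear points, and moving the middle one to the origin would
contradict Lemma~\ref{lem:collinear}. We call the corner \emph{positive} if
$t\wedge s>0$. The corners form a compact set on which $t\wedge s$ does not vanish,
so the positive corners form a compact set as well.

\begin{lemma}\label{lem:successor}
For every $t\in T$ there is $s$ such that $(t,s)$ is a positive corner.
\end{lemma}

\begin{proof}
Put $b=b(t)$. Choose points $p_j\in\partial S\setminus C(t)$ such that the arcs
$[b,p_j]$ shrink to $b$. Each $p_j$ is outside the closed set $S+t$ and is a limit of
points outside $S$. So \eqref{eq:third} gives $s_j$ with $s_j,s_j-t\in\Sigma^*$ and
$p_j\in C(s_j)$. Passing to a subsequence, we have $s_j\to s$. Then $b\in S+s$, and
$(t,s)$ is a corner.

Suppose that $t\wedge s<0$. Fix $n$ with $\ip nt<0$ and $\ip ns<0$, and let $q\in S$
be extreme in direction $n$. For large $j$, Lemma~\ref{lem:order} applies with
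$v=s_j$, $w=t$ and this $q$. It gives $p_j<b$ in $\partial S\setminus\{q\}$. This
means that $q\in[b,p_j]$ for all large $j$, which is impossible because $q\ne b$.
\end{proof}

A positive corner gives the configuration of Figure~\ref{fig:arcs}.

\begin{lemma}\label{lem:six}
Let $(t,s)$ be a positive corner, and let $b\in S\cap(S+t)\cap(S+s)$. With indices
modulo $6$, put
\begin{gather*}
(v_0,\dots,v_5)=(t,\ s,\ s-t,\ -t,\ -s,\ t-s),\\
C_j=C(v_j),\qquad G_j=[b(v_j),a(v_{j+1})].
\end{gather*}
If $C_j$ and $C_{j+1}$ have a common point, then $G_j$ consists of this point.
Moreover,
\begin{equation*}
G_0=\{b\},\qquad G_2=\{b-t\},\qquad G_4=\{b-s\},
\end{equation*}
and the closed path
\begin{equation}\label{eq:word}
C_0\,C_1\,G_1\,C_2\,C_3\,G_3\,C_4\,C_5\,G_5
\end{equation}
runs exactly once around $\partial S$.
\end{lemma}

\begin{proof}
We have $v_{j+1}-v_j=v_{j+2}\in T$ and $v_j\wedge v_{j+1}=t\wedge s>0$. Choose $n_j$
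having negative inner product with $v_j$ and with $v_{j+1}$, and let $q_j\in S$ be
extreme in direction $n_j$. By Lemma~\ref{lem:order}, the path $C_jG_jC_{j+1}$ is an
arc which omits $q_j$, and the first assertion holds. The formulas for
$G_0,G_2,G_4$ follow, since
\begin{equation*}
b\in C_0\cap C_1,\qquad b-t\in C_2\cap C_3,\qquad b-s\in C_4\cap C_5.
\end{equation*}
Consequently
\begin{equation}\label{eq:three-arcs}
\begin{gathered}
[b,b-t]=C_1G_1C_2,\qquad[b-t,b-s]=C_3G_3C_4,\\
[b-s,b]=C_5G_5C_0.
\end{gathered}
\end{equation}

It remains to show that the three distinct points $b,b-t,b-s$ are in
counterclockwise order. Suppose instead that their counterclockwise order is
$b,b-s,b-t$. The arcs in \eqref{eq:three-arcs} omit $q_1$, $q_3$ and $q_5$,
respectively. So $q_5$ is interior to $[b,b-s]$, $q_3$ is interior to $[b-s,b-t]$,
and $q_1$ is interior to $[b-t,b]$. Thus $q_1,q_3,q_5$ are distinct and in clockwise
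order. On the other hand, $-n_1,-n_3,-n_5$ lie in the open normal cones at the
vertices $s,0,t$ of a positively oriented triangle. Hence $n_1,n_3,n_5$ are in
counterclockwise order. This contradicts \eqref{eq:extreme}.
\end{proof}

\subsection{Closing the gaps}

For $\eps>0$ and an arc $I\subset\partial S$, let $N_\eps(I)$ be the largest number
of nonoverlapping subarcs of $I$ of diameter at least $\eps$. The subarcs may share
endpoints. By uniform continuity of a parametrization of $\partial S$, the integers
$N_\eps(I)$ are bounded for each fixed $\eps$. Two arcs which are translates of each
other have the same count. If an arc $IJ$ is the concatenation of $I$ and $J$, then
\begin{equation}\label{eq:additive}
N_\eps(I)+N_\eps(J)\le N_\eps(IJ)\le N_\eps(I)+N_\eps(J)+1,
\end{equation}
because at most one of the subarcs has the junction in its interior. Finally, if
$N_\eps(I)\le1$, then the ends of $I$ are less than $2\eps$ apart. Otherwise we could
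cut $I$ at a point at distance $\eps$ from one end and obtain two subarcs.

\begin{lemma}\label{lem:close}
There is a positive corner $(t,s)$ such that $S\cap(S-t)\cap(S-s)\ne\emptyset$.
\end{lemma}

\begin{proof}
Fix $\eps>0$, and define
\begin{equation*}
\ell_\eps(t)=N_\eps\bigl([a(t),a(-t)]\bigr)\qquad(t\in T).
\end{equation*}
This function takes finitely many values, so it has a maximum at some $t\in T$.
Choose $s$ by Lemma~\ref{lem:successor}, and use the notation of
Lemma~\ref{lem:six}. Put $I=C_1G_1C_2$. Since $a(t)\ne a(-t)$ and $a(s)\ne a(-s)$, the
decomposition \eqref{eq:word} gives
\begin{equation*}
[a(t),a(-t)]=C_0\,I,\qquad[a(s),a(-s)]=I\,C_3\,G_3.
\end{equation*}
As $s\in T$, maximality and \eqref{eq:additive} imply
\begin{equation*}
N_\eps(I)+N_\eps(C_3)+N_\eps(G_3)\le\ell_\eps(s)\le\ell_\eps(t)
\le N_\eps(C_0)+N_\eps(I)+1.
\end{equation*}
But $C_3=C_0-t$, so $N_\eps(G_3)\le1$. The ends of $G_3$ are therefore points of
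$S\cap(S-t)$ and $S\cap(S-s)$ at distance less than $2\eps$.

Now let $\eps\to0$. Along a subsequence, the positive corners just constructed
converge to a positive corner, and the two ends converge to one point. This point
lies in the required intersection.
\end{proof}

\subsection{The lattice tiling}

The last step is the sufficiency of the six-arc condition, as in \cite{BN91}. We
give a proof by winding numbers, which needs no regularity of the arcs.

\begin{proof}[Proof of Theorem~\ref{thm:geometry}]
Take $(t,s)$ from Lemma~\ref{lem:close}, together with points
\begin{equation*}
b\in S\cap(S+t)\cap(S+s),\qquad c\in S\cap(S-t)\cap(S-s).
\end{equation*}
Then $c+s\in C_1\cap C_2$, $c\in C_3\cap C_4$ and $c+t\in C_5\cap C_0$. By
Lemma~\ref{lem:six}, all the gaps are points. Thus $\partial S$ is the concatenation
of $C_0,\dots,C_5$, and these arcs join the successive points
\begin{equation*}
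c+t,\quad b,\quad c+s,\quad b-t,\quad c,\quad b-s,\quad c+t.
\end{equation*}
This list shows that, for $j=0,1,2$, the arc $C_{j+3}$ is $C_j-v_j$ traversed
backwards.

Consider the following polygonal paths, which have the same ends as the arcs:
\begin{align*}
P_0&:\ c+t\to b+t-s\to b,& P_3&:\ b-t\to b-s\to c,\\
P_1&:\ b\to c+s,& P_4&:\ c\to b-s,\\
P_2&:\ c+s\to b\to b-t,& P_5&:\ b-s\to b+t-s\to c+t.
\end{align*}
Again $P_{j+3}$ is $P_j-v_j$ traversed backwards. In the closed path
$P_0\cdots P_5$, three segments are traversed once in each direction. What remains is
the boundary of the parallelogram $\Pi$ with vertices $b$, $b-t$, $b-s$, $b+t-s$. It
is positively oriented, since $(-t)\wedge(t-s)=t\wedge s>0$, and $\Pi$ is a
fundamental domain of the lattice $\Gamma=\Z t+\Z s$.

For $j=0,1,2$, let $w_j(x)$ be the winding number about $x$ of the closed path which
follows $C_j$ and returns along $P_j$. It is defined outside a null set, because
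$|\partial S|=0$, and it vanishes for large $|x|$. Additivity of winding numbers gives
\begin{equation*}
\one_\Omega(x)-\one_\Pi(x)=\sum_{j=0}^2\bigl(w_j(x)-w_j(x+v_j)\bigr)
\qquad\text{for almost every }x.
\end{equation*}
We sum this identity over $x+\Gamma$. Only finitely many terms are nonzero, and the
right-hand side cancels because $v_j\in\Gamma$. Hence
\begin{equation*}
\sum_{\gamma\in\Gamma}\one_\Omega(x+\gamma)
=\sum_{\gamma\in\Gamma}\one_\Pi(x+\gamma)=1
\qquad\text{for almost every }x.\qedhere
\end{equation*}
\end{proof}

\section{Weaker assumptions}\label{sec:weaker}

We now show that a lattice tiling follows from two hypotheses which are formally
weaker than spectrality. The geometric part of the proof does not change.

\subsection{Products}

Weak tiling passes from a product to its factors \cite{KLM23}. The criterion of
Section~\ref{sec:main} has a similar property. As in \cite{W26}, we move the windows
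in the first factor only.

\begin{proposition}\label{prop:product}
Let $\Omega\subset\R^d$ be a nonempty bounded open set, and let $K\subset\R^k$ be
measurable with $0<|K|<\infty$. If $\Omega\times K$ is spectral, then the conclusions
of Theorem~\ref{thm:criterion} hold for $\Omega$.
\end{proposition}

\begin{proof}
Dilate $K$ so that $|\Omega\times K|=1$, and let $\{e_\lambda\}$ be an orthonormal
basis of exponentials on the product. It is an orthonormal basis on $W\times K$ for
every translate $W$ of $\Omega$. Regard a function on $\R^d\times K$ as a function on
$\R^d$ with values in $L^2(K)$. Its support is then a subset of $\R^d$. Since
$|K|<\infty$, every $e_\lambda$ is a bounded function of this kind.

Define $\widehat f(\lambda)$, $F$ and $[f,g]$ as in Section~\ref{sec:main}, reading
products such as $F\,\overline G$ as inner products in $L^2(K)$. Then
\eqref{eq:bessel}, \eqref{eq:reproduce} and \eqref{eq:window} hold for the same
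reasons as before. The form is Hermitian and is invariant under simultaneous
translations in $\R^d$. Define $\Sigma\subset\R^d$ by \eqref{eq:sigma}. The proofs of
Lemma~\ref{lem:support} and of the spectral case of Theorem~\ref{thm:criterion} use
only these properties, so they apply word for word.
\end{proof}

With Theorem~\ref{thm:geometry}, this shows that (iv) implies (iii) in
Theorem~\ref{thm:main}. If (iii) holds, then $\Omega\times[0,1]$ tiles $\R^3$ by a
lattice and is spectral, which gives (iv). The proof of Theorem~\ref{thm:main} is
complete.

\subsection{Nearly orthogonal bases}

A complete system $\{e_\lambda\}$ in $L^2(\Omega)$ is a Riesz basis with constant
$\kappa\ge1$ if
\begin{equation*}
\kappa^{-1}\sum|c_\lambda|^2\le\int_\Omega\Bigl|\sum c_\lambda e_\lambda\Bigr|^2
\le\kappa\sum|c_\lambda|^2
\end{equation*}
for all finite sums. Such a basis does not force tiling: the regular octagon has
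one \cite{DL22}. Its constant, however, cannot be arbitrarily close to one. For the
disk, a bound of this kind was first proved in \cite{KNO23}. The following general
statement results from Theorem~\ref{thm:main} by Beurling's method of weak limits.

\begin{proposition}
Let $\Omega$ be as in Theorem~\ref{thm:main}, with $|\Omega|=1$. If $L^2(\Omega)$ has
Riesz bases of exponentials with constants $\kappa_n\to1$, then $\Omega$ tiles the
plane by a lattice.
\end{proposition}

\begin{proof}
Let $\Lambda_n$ be the frequency sets. The lower bound, applied to
$e_\lambda-e_{\lambda'}$, shows that they are separated by a constant independent of
$n$. Along a subsequence, their counting measures converge vaguely to the counting
measure of a separated set $\Lambda$. An invertible operator and its adjoint have the
same upper and lower bounds, so
\begin{equation*}
\kappa_n^{-1}\|f\|^2\le\sum_{\lambda\in\Lambda_n}|\widehat f(\lambda)|^2
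\le\kappa_n\|f\|^2\qquad(f\in L^2(\Omega)).
\end{equation*}
For $f\in C_c^\infty(\Omega)$, the transform $\widehat f$ decays rapidly and we may
pass to the limit. This gives
$\sum_{\lambda\in\Lambda}|\widehat f(\lambda)|^2=\|f\|^2$, which extends by density to
all of $L^2(\Omega)$. Hence $\{e_\lambda\}_{\lambda\in\Lambda}$ is complete. Taking for
$f$ the restriction of $e_\lambda$ to $\Omega$, which has norm one, shows that the
system is orthogonal. Thus $\Omega$ is spectral, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
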